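\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Hybrid bounds for twists of $GL(3)$ $L$-functions]
{Hybrid bounds with exponent $3/5$ for twists of $GL(3)$ $L$-functions to composite moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

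\begin{abstract}
We bound the $L$-function of an arbitrary Hecke--Maass cusp form $\pi$ for $SL(3,\Z)$,
twisted by a primitive character $\chi$ of conductor $M=M_1M_2$ with $(M_1,M_2)=1$,
uniformly in $M$ and $T=2+|t|$. For $M^{2/5}T^{-1/10}\ll M_1\ll (MT)^{2/5}$ we prove
$$
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_{\pi,\eps}(MT)^{3/5+\eps}.
$$
This range contains the one in which Sun obtained exponents larger than $3/4-1/52$.
For squarefree $M$ we also obtain a subconvex bound for all sizes of $M_1$, $M_2$ and $t$.
It equals $M^{5/8+\eps}T^{3/5+\eps}$ when $M_1\asymp M_2$.
\end{abstract}

\keywords{Hybrid bounds, $GL(3)$ $L$-functions, twists, periods}
\subjclass[2020]{11F66, 11M41}
\maketitle
\tableofcontents

\section{Introduction}

Fix a Hecke--Maass cusp form $\pi$ for $SL(3,\Z)$, with Fourier coefficients
$\lambda(n_1,n_2)$ and $\lambda(1,1)=1$. For a primitive character $\chi$ modulo $M$,
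the series
\[
L(s,\pi\otimes\chi)=\sum_{n\ge1}\lambda(1,n)\chi(n)n^{-s}
\]
extends to an entire function. Put $T=2+|t|$ and $Q=MT$. The convexity bound at
$s=1/2+it$ is $Q^{3/4+\eps}$, and the hybrid subconvexity problem asks for a smaller
exponent when $M$ and $t$ vary together.

For general $\pi$, the first subconvex bounds are due to Munshi, who treated
products of two primes \cite{M2}, the $t$-aspect \cite{M3} and prime moduli \cite{M4}.
Sun \cite{S} combined the first two of these methods. Her main theorem gives the bound
$Q^{3/4-\delta+\eps}$, with $0<\delta<1/52$, when $M=M_1M_2$ is a product of two primes,
$|t|\geq1$, and $M_1$ lies in a certain subinterval of
\begin{equation}\label{sun}
\max\{(M|t|)^{1/3},\,M^{1/2}|t|^{-3/4}\}<M_1<(M|t|)^{2/5}.
\end{equation}
For prime $M$, Lin \cite{Lin} obtained $Q^{3/4-1/36+\eps}$, and Huang and Xu \cite{HX}
improved this to $M^{23/32+\eps}T^{27/40+\eps}$. Lin and Michel \cite{LM} reached the
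exponent $27/40$ at $t=0$ when $M$ has a prime factor of size $M^{2/5+o(1)}$, and they
remark that their method also gives a hybrid bound with this exponent. For $M=1$,
Aggarwal, Leung and Munshi \cite{ALM} proved the bound $T^{5/8+\eps}$.
More is known for self-dual $\pi$, where central values are nonnegative. In that case
Ganguly, Humphries, Lin and Nunes \cite{GHLN} obtained $M^{5/8+\eps}T^{3/5+\eps}$ for all
$M$, and $Q^{3/5+\eps}$ for suitably factorable $M$.

We prove hybrid bounds of this strength without assuming self-duality.

\begin{theorem}\label{t1}
Let $\chi$ be primitive modulo $M=M_1M_2$, where $M_1,M_2$ are any coprime positive
integers with $M^{2/5}T^{-1/10}\ll M_1\ll (MT)^{2/5}$. Then
\[
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_{\pi,\eps}(MT)^{3/5+\eps}.
\]
\end{theorem}

The geometric mean of the two lower bounds in \eqref{sun}, with weights $3/5$ and $2/5$,
is $M^{2/5}|t|^{-1/10}$. So Theorem \ref{t1} covers the whole range of \cite{S}, and it
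raises the saving from less than $1/52$ to $3/20$. Our second result has no restriction on
the sizes of the factors.

\begin{theorem}\label{t2}
Let $\chi$ be primitive modulo a squarefree $M=M_1M_2$, where $1\le M_1\le M_2$. Then for
all real $t$,
\[
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_{\pi,\eps}
Q^{\eps}\left(Q^{3/5}M_1^{1/20}+M^{2/3}T^{1/3}M_1^{-1/12}\right).
\]
For $M_1\asymp M_2$ the right side is $\ll M^{5/8+\eps}T^{3/5+\eps}$.
\end{theorem}

Both are special cases of the following estimate.

\begin{theorem}\label{t3}
Let $\chi$ be primitive modulo $M=q_0q_1q_2q_3$, where the $q_i$ are pairwise coprime and
$q_1q_2$ is squarefree. If $q_2q_3^2\le R\le q_2q_3^2T$, then
\[
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_{\pi,\eps}
Q^{\eps}\left(QR^{-1/2}q_1^{-1/4}+(QR)^{1/3}q_1^{1/4}\right).
\]
\end{theorem}

For Theorem \ref{t1} take $q_3=M_1$, $q_0=M_2$ and $R\asymp Q^{4/5}$. For Theorem \ref{t2}
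take $q_1=M_1$, $q_2=M_2$ and $R=\max\{M_2,Q^{4/5}M_1^{-3/5}\}$.

\begin{remark}
Theorem \ref{t3} gives $Q^{3/5+\eps}$ whenever one can take $q_1=1$ and
$Q^{4/5}/T\le q_2q_3^2\le Q^{4/5}$. This includes every squarefree $M$ whose prime factors
are at most $T$. In the setting of Theorem \ref{t2} the exponent is at most $9/14$ as soon
as $M_2\le Q^{13/14}$. Indeed, Theorem \ref{t2} shows this for $M_1>Q^{2/7}$, and otherwise
we take $q_0=M_1$, $q_2=M_2$ and $Q^{5/7}\le R\le Q^{13/14}$.
One would like to have the exponent $3/5$ for all $M$ and $t$. We do not prove this:
for prime $M$ and bounded $t$, Theorem \ref{t3} gives only $2/3$.
\end{remark}

We now reduce Theorem \ref{t3} to two propositions. Let
$\mathcal L=|L(1/2+it,\pi\otimes\chi)|$. We may replace $t$ by a point $t'$ at which
$|L(1/2+it',\pi\otimes\chi)|(1+|t'-t|)^{-10}$ is maximal, and $R$ by the nearest admissible
value. Thus we may assume that $Q$ is large, that $\mathcal L\geq1$, and that
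\begin{equation}\label{max}
|L(\tfrac12+it+iy,\pi\otimes\chi)|\le \mathcal L\,(1+|y|)^{10}\qquad(y\in\R).
\end{equation}
Write $R=q_2q_3^2K$. Our amplifier will have length
$L=Q^{\eps}\max\{1,(R^5q_1^3/Q^4)^{1/3}\}$. Put
\begin{equation}\label{DN}
\mathcal D=\frac{R^3q_1^2}{L},\qquad \mathcal N=\frac{L^3Q^4}{R^5q_1^3}.
\end{equation}
It suffices to prove $\mathcal L^4\ll Q^{O(\eps)}\mathcal D(1+\mathcal N)$.

Choose $V\in C_c^\infty(0,\infty)$ with $\sum_{j\in\Z}V(x/2^j)=1$, and let
\[
S(N)=\sum_n\frac{\lambda(1,n)\chi(n)}{n^{1/2+it}}V\left(\frac nN\right).
\]
Mellin inversion and the functional equation give $S(N)\ll\min\{N,Q^3/N\}^{1/2+\eps}$ and
$L(1/2+it,\pi\otimes\chi)=\sum_jS(2^j)$. So only the range
\begin{equation}\label{range}
\mathcal D^{1/2}\le N\le Q^3\mathcal D^{-1/2}
\end{equation}
needs attention. We shall show that in this range
\begin{equation}\label{wr}
|S(N)^2-S(2N)S(N/2)|\le\mathcal B^2,\qquad
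\mathcal B^2\ll Q^{O(\eps)}\big(\mathcal D(1+\mathcal N)\big)^{1/2}+Q^{-\eps/2}\mathcal L^2,
\end{equation}
with $\mathcal B$ independent of $N$. Then the numbers $a_j=|S(2^j)|$ satisfy
\[
a_{j-1}+a_{j+1}\ge2\sqrt{a_{j-1}a_{j+1}}\ge 2a_j-2\mathcal B,
\]
so $a_j+\mathcal Bj^2$ is convex in the range \eqref{range}. Comparison with the endpoints
gives $\mathcal L\ll Q^{O(\eps)}\mathcal D^{1/4}+\mathcal B\log^3Q$, and Theorem \ref{t3}
follows.

The weight $V(x_1)V(x_2)-V(x_1/2)V(2x_2)$ in \eqref{wr} has integral zero against
$\mathrm dx_2/x_2$ on each hyperbola $x_1x_2=\mathrm{const}$. By Mellin inversion in
$x_1x_2$, it is therefore enough to bound
\[
\mathcal S(N)=\sum_{n_1,n_2}\frac{\lambda(1,n_1)\lambda(1,n_2)\chi(n_1n_2)}{(n_1n_2)^{1/2+it}}
V_1\left(\frac{n_1n_2}{N^2}\right)V_2\left(\frac{n_2}{N}\right),
\]
where $V_1,V_2\in C_c^\infty(0,\infty)$ and $\int V_2(x)\dd x/x=0$. Our estimates will
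depend only on the supports and on finitely many derivatives of $V_1,V_2$. In \eqref{period}
we define a period $\mathcal P(N)$ of a vector in $\pi$ against a theta series on $GL(2)$.
Then \eqref{wr} follows from the next two statements.

\begin{proposition}\label{p1}
There is a number $\mathfrak z$ with $|\mathfrak z|=(Q/q_3)^{-5/2}Q^{O(\eps)}$ such that
\[
\mathfrak z^{-1}\mathcal P(N)=\mathcal S(N)+O(Q^{-\eps/2}\mathcal L^2).
\]
\end{proposition}

\begin{proposition}\label{p2}
In the range \eqref{range},
\[
\mathfrak z^{-1}\mathcal P(N)\ll
Q^{O(\eps)}\big(\mathcal D(1+\mathcal N)\big)^{1/2}+Q^{-\eps/2}\mathcal L^2 .
\]
\end{proposition}

\begin{remark}
We do not use the circle method. The scheme of Proposition \ref{p2}, an amplified
relative pre-trace inequality for a microlocalized vector, comes from the work of Iwaniec
and Sarnak \cite{IS}, Nelson and Venkatesh \cite{NV}, Nelson \cite{N} and Marshall \cite{Ma};
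see also \cite{HN} and \cite{Y}. The local computation in Section 3 is a version of the
generalized Birch lemma of \cite{KMS}, and unipotent translates of spherical vectors appear
as test vectors in \cite{BKL}. Theorem \ref{t1} resembles Heath-Brown's hybrid bound
for Dirichlet $L$-functions \cite{HB}. Our exponents come from choosing the size of the
spectral family separately at each place, and from a sharp count of the resulting
matrices. Uniformity in $t$ rests on the positivity of the Jacobian \eqref{jac}.
Theorem \ref{t1} uses no estimate for complete character sums other than Gauss sums.
\end{remark}

\noindent{\bf Notation.} The number $\eps>0$ is small and fixed, and implied constants
may depend on $\pi$ and $\eps$. We write $X\lesssim Y$ for $X\ll Q^{O(\eps)}Y$; this absorbs a
constant factor for each prime dividing $M$. Negligible means $O_A(Q^{-A})$ for every $A$.
The letter $\nu$ denotes a place of $\Q$. We write $E_{ij}$ for the elementary matrices,
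$e_i$ for the standard columns and $e_i^*$ for the standard rows.

\section{Test vectors and theta series}

\noindent{\bf 2.1. Vectors in $\pi$.}
Let $G=PGL(3)$, let $H=GL(2)$ be embedded as the upper left block, and let $U_2\subset H$ be
the upper unipotent subgroup. Put $[G]=G(\Q)\backslash G(\A)$ and
$[H]=H(\Q)\backslash H(\A)$. The groups $G(\Z_p)$ and $H(\Z_p)$ have volume one. Let $\psi$
be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. Let $\bchi$ be the Hecke
character with $\bchi_p(p)=\chi(p)p^{-it}$ for $p\nmid M$, so that $\bchi_\infty(x)=x^{it}$
for $x>0$.

A pure tensor $v=\otimes v_\nu$ in $\pi$ gives the cusp form
\[
\phi_v(x)=\sum_{\gamma\in U_2(\Q)\backslash H(\Q)}W_v(\gamma x),
\qquad W_v=\prod_\nu W_{v_\nu}.
\]
The spherical vector $v_p^0$ has $W(\diag(rn,r,1))=\lambda(r,n)/rn$ when $r,n$ are powers of
$p$, and $\lambda(r,n)\ll(rn)^{2/5+\eps}$ by \cite{LRS}. At each place
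$\|v_\nu\|^2=\int_{U_2\backslash H}|W_{v_\nu}|^2$ is an invariant norm \cite{Be,Ba}. Every
smooth $\psi$-equivariant function on $H(\R)$ with compact support modulo $U_2(\R)$ is the
restriction of $W_{v_\infty}$ for a unique smooth vector $v_\infty$, which depends on it
continuously \cite{J}.

If $T\ge Q^{2\eps}$, we put $\kappa_\infty=-t/2\pi$. At a cost of $Q^{O(\eps)}$ we then assume
$Q^\eps\le K\le TQ^{-\eps}$. If $T<Q^{2\eps}$, we put $\kappa_\infty=1$ and assume $K=1$. In
both cases let $\Delta=|\kappa_\infty|/K\geq 1$. Let $\mathscr S$ be the set of places dividing
$q_0q_1q_2\infty$. Define an idele $\kappa$ by $\kappa_p=p^{-n}$ for $p^n\,\|\,q_0q_1q_2$ and
$\kappa_p=1$ for the other primes. Put
\[
\mathsf b=\begin{pmatrix}\kappa^2&0\\0&\kappa\end{pmatrix},\quad
\mathsf n=\begin{pmatrix}1&-1\\0&1\end{pmatrix},\quad
\mathsf a(\eta)=\begin{pmatrix}1&0\\2\eta-2&\eta\end{pmatrix},\quad
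\mathsf u=\begin{pmatrix}1&0&-1\\0&1&2\\0&0&1\end{pmatrix}.
\]
Note that $\mathsf a(\eta)$ commutes with $\mathsf u$. Let $g\in G(\A)$ have component
$\mathsf u\mathsf b^{-1}$ at the places in $\mathscr S$, and $1$ elsewhere.

At each prime we choose a vector $v_p$ and a compact open subgroup $J_p$ that acts on it by
a character.
\begin{itemize}
\item If $p\nmid q_1q_2q_3$, then $v_p=v_p^0$ and $J_p=G(\Z_p)$.
\item If $p\mid q_1q_2$, then
\begin{equation}\label{vp}
v_p=\frac1p\Big(\sum_{x\bmod p}\pi(1+xp^{-1}E_{13})v_p^0+\pi(\mathsf b)v_p^0\Big).
\end{equation}
The terms correspond to the $p+1$ lattices strictly between $\langle e_1,e_2,pe_3\rangle$ and
$\langle p^{-1}e_1,e_2,e_3\rangle$. For $p\mid q_1$ let $J_p$ be the stabilizer of these two
lattices; it has volume $\asymp p^{-2}$. For $p\mid q_2$ let $J_p$ be its subgroup
$\mathsf bI\mathsf b^{-1}$, where $I\subset G(\Z_p)$ is the lower triangular Iwahori subgroup;
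it has volume $\asymp p^{-3}$.
\item If $p^n\,\|\,q_3$, then $\pi_p\otimes\bchi_p$ has conductor $p^{3n}$ and $L$-factor $1$.
Let $v_p$ be its newvector \cite{JPSS}, viewed in $\pi_p$. Let $J_p\subset G(\Z_p)$ consist of
the matrices with bottom row $\equiv(0,0,*)\bmod p^{3n}$; it has volume $\asymp p^{-6n}$. By
\cite{Mat}, $W_{v_p}|_H$ is supported on $U_2(\Q_p)H(\Z_p)$ and equals $\bchi_p^{-1}\circ\det$ on
$H(\Z_p)$.
\end{itemize}
In \eqref{vp}, the average over $x$ has Whittaker function
$W_{v^0_p}(h)1_{p\mid h_{21}}$ on $H$. Matrices with primitive bottom row contribute $O(1/p)$
to its squared norm. The others contribute $\ll\sum_{p\mid r}|\lambda(r,n)|^2/r^2n\ll1/p$, where
$r,n$ run over powers of $p$. Hence
\begin{equation}\label{vnorm}
\|v_p\|^2\ll1/p\quad(p\mid q_1q_2),\qquad \|v_p\|^2\ll1\quad(p\mid q_3).
\end{equation}

At infinity let $\Xi=K^{-1}(E_{21}+E_{32})$. Let $\mathfrak j\subset\operatorname{Lie}G(\R)$
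be the set of elements
\[
s_1\Xi+s_2\Xi^2+Y',\qquad |s_1|,|s_2|\le1,\quad |Y'_{ij}|\le K^{j-i-1/2}.
\]
Put $J_\infty=\exp(c\,\mathfrak j)$ with a small constant $c>0$, so that
$\vol J_\infty\asymp K^{-3}$. Put $\mathrm d\psi(Y)=2\pi i(Y_{12}+Y_{23})=2\pi iK\operatorname{tr}(\Xi Y)$
and $D_Y=\pi(Y)-\mathrm d\psi(Y)$. Since $\mathrm d\psi$ kills commutators with $\Xi$ and $\Xi^2$,
\begin{equation}\label{lie}
[\mathfrak j,\mathfrak j]\subset O(1)\mathfrak j,\qquad \mathrm d\psi([\mathfrak j,\mathfrak j])\ll1 .
\end{equation}

\begin{lemma}\label{l1}
Let $T\ge Q^{2\eps}$. There is a vector $v_\infty$ with the following properties.

(1) We have $W_{v_\infty}(1)=1$. The function $W_{v_\infty}|_H$ is supported on matrices with
determinant $\asymp1$ and bottom row $O(K)$.

(2) Let $v'=D_{Y_1}\cdots D_{Y_j}v_\infty$ with $j\ge0$ and $Y_i\in\mathfrak j$. Then
$W_{v'}\ll_j1$ and $\|v'\|^2\lesssim K^{-5/2}$. For lower triangular $h\in H(\R)$, the value
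$W_{v'}(h)$ is negligible unless
\begin{equation}\label{loc}
|h_{11}-1|+|h_{22}-1|+K|h_{21}|\ll K^{-1/2}Q^{\eps/4}.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\R^3$ let $n_x=1+K^{1/2}(x_1E_{12}+x_2E_{23})+K^{3/2}x_3E_{13}$. Let $\mathscr C$ be
the class of sums of $O(1)$ vectors
\[
\int_{\R^3}w(x)\psi_\infty(-K^{1/2}(x_1+x_2))\,\pi(n_x)v^0\dd x ,
\]
where $w$ runs over a bounded subset of $C_c^\infty(\R^3)$ and $v^0$ over a fixed finite set of
smooth vectors. Let $v_\infty$ be one such integral, with $\int w=1$, $W_{v^0}(1)=1$ and
$W_{v^0}|_H$ compactly supported modulo $U_2$. Then (1) is clear.

The operators $D_Y$, $Y\in\mathfrak j$, preserve $\mathscr C$, after enlarging the constants.
To see this, write $\operatorname{Ad}(n_x^{-1})Y=Y^++Y^-$ with $Y^+$ strictly upper
triangular and $Y^-$ lower triangular. By \eqref{lie}, $Y^-$ and $\mathrm d\psi(Y^+-Y)$ are
polynomials in $x$ with bounded coefficients. The term $D_{Y^+}$ acts on the integrand as a
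vector field in $x$ with coefficients of the same kind, and partial integration moves it to
$w$.

Whittaker functions of cusp forms are bounded. So $W_{v'}\ll1$ and $\|v'\|\ll1$ on $\mathscr C$.
On $H$, the operators $D_Y$ with $Y=K^{3/2}E_{13}$ and $Y=K^{1/2}E_{23}$ are multiplication
by $2\pi iK^{3/2}h_{21}$ and $2\pi iK^{1/2}(h_{22}-1)$. For lower triangular $h$ and
$s=h_{21}/h_{22}$, the left equivariance of $W_{v'}$ gives
\[
2\pi i\,(h_{11}/h_{22}-1)W_{v'}(h)=W_{D_Yv'}(h),\qquad Y=E_{12}+s(E_{11}-E_{22})-s^2E_{21},
\]
and $K^{1/2}Y\in O(1)\mathfrak j$ when $s\ll1/K$. Iterating these three identities shows that
$W_{v'}$ is negligible outside \eqref{loc}, both pointwise and in $L^2$. The set \eqref{loc}
has measure $\lesssim K^{-5/2}$.
\end{proof}

If $T<Q^{2\eps}$, we take $W_{v_\infty}|_H$ to be a smooth approximate identity of width
$Q^{-3\eps}$ on the lower triangular group. By continuity, each Sobolev norm of $v_\infty$ is
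$\lesssim1$. So the bound for $\|v'\|$ in Lemma \ref{l1} holds in this case too. We put
$v=\otimes v_\nu$ and $J=\prod J_\nu$.

\medskip
\noindent{\bf 2.2. The theta series.}
For a Schwartz function $\varphi$ on rows of length two, put
\[
\omega(h)\varphi(\mathbf x)=|\det h|^{1/2}\varphi(\mathbf xh),\quad
\theta_\varphi(h)=\sum_{\mathbf x\in\Q^2}\omega(h)\varphi(\mathbf x),\quad
\varphi^\sharp(a,b)=\int\varphi(a,y)\psi(by)\dd y .
\]
Poisson summation gives $\theta_\varphi(h)=\sum_{a,b\in\Q}(\omega(h)\varphi)^\sharp(a,b)$, and the
term $(a,b)$ has frequency $-ab$ along $U_2$. For even $\varphi$, the symplectic Fourier
transform $\widehat\varphi$ interchanges the two variables of $\varphi^\sharp$. It intertwines
$\omega(h)$ with $\omega(h/\det h)$.

Let $\mathscr V$ be the space of even Schwartz functions on $\R^2$ such that
$\varphi^\sharp$ is supported in a fixed compact subset of $(\R^\times)^2$ and $\varphi$ has
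integral zero on each line through the origin. It is stable under the Lie algebra and under
$\varphi\mapsto\widehat\varphi$. There is $\varphi^0_\infty\in\mathscr V$ with
\[
(\varphi_\infty^0)^\sharp(1/y,y)=\tfrac12V_2(|y|).
\]
Indeed, the generator of the centre acts on $\varphi^\sharp$ as $a\partial_a-b\partial_b$, its
image has vanishing line integrals, and $V_2$ has a compactly supported primitive with respect
to $\mathrm dy/y$. Let $\varphi_p^0$ be the indicator of $\Z_p^2$.

For $p\in\mathscr S$ let $\mu_p$ be the Haar probability measure on $\Z_p^\times$. Let
$\mu_\infty$ be the uniform probability measure on $|\eta-1|\le cK^{-1/2}$, or the point mass
at $1$ if $T<Q^{2\eps}$. Put $\varphi_\nu=\varphi_\nu^0$ for $\nu\notin\mathscr S$, and
\begin{equation}\label{phi}
\varphi_\nu=\int\bchi_\nu(\eta)\,\omega(\mathsf a(\eta)\mathsf n\mathsf b^{-1})\varphi_\nu^0\dd\mu_\nu(\eta)
\qquad(\nu\in\mathscr S).
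\end{equation}
Let $B=|\kappa|^3/N^2$, and let $z_N\in H(\R)$ be the scalar $N$. We define
\begin{equation}\label{period}
f(h)=\bchi(\det h)V_1\Big(\frac{B}{|\det h|}\Big)\theta_\varphi(hz_N),\qquad
\mathcal P(N)=\int_{[H]}\phi_v(hg)f(h)\dd h .
\end{equation}

For $p^n\,\|\,q_0q_1q_2$, the integral \eqref{phi} is, after a dilation of $\mathbf x$, a multiple
of the integral of $\bchi_p(\eta)$ over $\eta x_2\equiv2x_2-x_1\bmod p^n$, with
$\mathbf x\in\Z_p^2$. Since $\chi$ is primitive, this last integral is
\begin{equation}\label{phip}
\frac{\bchi_p(2-x_1/x_2)}{p^n-p^{n-1}}\quad\text{if $x_2$ and $2x_2-x_1$ are units,}
\end{equation}
and zero otherwise.

Define the height $\hgt(h)=\max_{0\ne\mathbf x\in\Q^2}|\det h|/\|\mathbf xh\|^2\gg1$, using the
standard adelic norm. Let $\mathcal Y\subset H(\A)$ be the set of elements
\begin{equation}\label{Y}
y=z\,(1+s\,\mathsf nE_{21}\mathsf n^{-1}),\qquad
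z\in[1,2]\times\widehat\Z^\times,\quad s\in[-1/\Delta,1/\Delta]\subset\R,
\end{equation}
with its uniform probability measure. Put $\mathcal A=q_0q_1q_2\Delta K^{1/2}$.

\begin{lemma}\label{l2}
There is a function $f^*\ge0$ on $[H]$, supported on $|\det h|\asymp B$, such that
$|f(h)|^2\ll\int_{\mathcal Y}f^*(hy)\dd y$ and
\[
\int_{[H]}f^*(h)\hgt(hg_0)\dd h\lesssim\mathcal A^{-1}
\]
for every $g_0\in H(\A)$ with $\prod_\nu\max\{\|g_0\|_\nu,\|g_0^{-1}\|_\nu\}\le Q^{O(1)}$.
\end{lemma}

\begin{proof}
The function $f_1=f\,\bchi^{-1}\circ\det$ is invariant under $\widehat\Z^\times$. Let $f^*$ be
the sum of the absolute squares of $f_1$ and of its derivatives under $z\partial_z$,
$\Delta^{-1}\partial_s$ and their product. The first assertion is Sobolev's inequality. We
have $\mathsf n^{-1}\mathsf a(\eta)\mathsf n=1+O(K^{-1/2})$ at infinity. So conjugation by this
matrix gives $E_{21}$ an upper right entry $O(1/K)$, and
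\[
\operatorname{Ad}\big((\mathsf a(\eta)\mathsf n\mathsf b^{-1})^{-1}\big)
(\Delta^{-1}\mathsf nE_{21}\mathsf n^{-1})\ll1 .
\]
Thus the derivatives have the same form as $f_1$, with $\varphi^0_\infty$ replaced by a
bounded family in $\mathscr V$ indexed by $\eta$. The argument below applies to any such family.

Let $\varphi'=\omega(\mathsf b)\varphi$. Then $\|\varphi'\|_1\ll1$. An element of $\mathscr V$ has
total variation $\ll(1+|\varsigma|)^{-2}$ on the line of slope $\varsigma=x_2/x_1$. The matrix
$\mathsf b\mathsf a(\eta)\mathsf n\mathsf b^{-1}$ carries a given line to one whose slope is
$\gg|\kappa_\infty|\min\{1,|\eta-\eta_0|\}$ in absolute value, for some $\eta_0$. Hence $\varphi'_\infty$ has
total variation $\ll(\Delta K^{1/2})^{-1}$ on each line through the origin. With \eqref{phip}
this gives $\|\varphi'\|_\infty\lesssim\mathcal A^{-1}$, and so
$\|\varphi\|_2^2\lesssim\mathcal A^{-1}$.

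The constant term of $\theta_\varphi(hz_N)$ consists of a sum of $\varphi'$ over the rational
multiples of one vector and a similar sum of $\widehat{\varphi'}$. Their coefficients are bounded
when $|\det h|\asymp B$. By \eqref{phip} and M\"obius inversion, each is
$\lesssim(q_0q_1q_2)^{-1}$ times a sum of the archimedean component over an arithmetic
progression on a line. That sum is bounded by the total variation, because the line
integral vanishes. So the constant term is $\lesssim\mathcal A^{-1}$. The vanishing of the
term $a=b=0$ also shows that the theta series decays rapidly once the height exceeds $Q^{O(1)}$.

Replace $h$ by $hg_0^{-1}$ and integrate over a Siegel set. There $h=n\diag(t_1,t_2)k$ and
$\hgt(h)\asymp|t_1/t_2|\gg1$, so the height cancels the modular character. The constant term
contributes $\lesssim\mathcal A^{-2}$. For the other terms we use Parseval's identity on $U_2$
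and the divisor bound for the number of pairs $(a,b)$ with a given product. Unfolding the sum
over $a,b\in\Q^\times$ then gives
\[
\lesssim\sup_k\int_{(\A^\times)^2}
\big|(\omega(kg_0^{-1}z_N)\varphi)^\sharp(x_1,x_2)\big|^2|x_1x_2|^{1+\eps}\,\mathrm d^\times x_1\,\mathrm d^\times x_2 .
\]
This integral is an Euler product. By Plancherel's theorem it is
$\lesssim\zeta(1+\eps)^2\|\varphi\|_2^2$.
\end{proof}

\section{Evaluating $\mathcal P(N)$}

We insert the Whittaker expansion in \eqref{period}, unfold, and replace $h$ by $h\mathsf b$.
This gives
\begin{equation}\label{unf}
\mathcal P(N)=\sum_{m\in\Q^\times}\int_{U_2(\A)\backslash H(\A)}W_v(h\mathsf bg)\,\bchi(\det h)\,
V_1\Big(\frac1{N^2|\det h|}\Big)(\omega(hz_N)\varphi')^\sharp\Big(\frac1m,m\Big)\dd h .
\end{equation}
At a place in $\mathscr S$, insert \eqref{phi} and replace $h$ by
$h\mathsf b\mathsf a(\eta)^{-1}\mathsf b^{-1}$. Use the coordinates
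\[
h=\begin{pmatrix}t_1t_2&0\\(t_3-t_2)/\kappa&t_3\end{pmatrix},\qquad
h'=\begin{pmatrix}t_1t_3&0\\(t_3-t_2)/\kappa&t_2\end{pmatrix}.
\]
Then $h\mathsf b\mathsf n\mathsf b^{-1}=(1-\kappa t_1E_{12})h'$, and right translation by
$\mathsf b\mathsf u\mathsf b^{-1}$ multiplies a Whittaker function at $h$ by
$\psi(\kappa(t_2+t_3))$. Apart from $V_1$ and $z_N$, the local integral is therefore
\begin{equation}\label{gauss}
\frac1{|\kappa|_\nu}\iint
W_{v_\nu}(h\mathsf b\mathsf a(\eta)^{-1}\mathsf b^{-1})\,
(\omega(h')\varphi^0_\nu)^\sharp\Big(\frac1m,m\Big)\frac1{|t_1|}
\prod_{i=1}^3\bchi_\nu(t_i)\psi(\kappa t_i)\frac{\mathrm dt_i}{|t_i|}\dd\mu_\nu(\eta),
\end{equation}
up to a normalizing constant $\asymp1$.

First let $\nu=p$ and use the spherical vector. Then $\eta$ has no effect. Multiplying $t_2$
or $t_3$ by a unit multiplies $h$ and $h'$ on the right by elements of $H(\Z_p)$ that are
diagonal modulo $p$. So the Gauss integrals in $t_2,t_3$ vanish unless $|t_2|=|t_3|=1$. In
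that case the amplitude depends only on $|t_1|$, which forces $|t_1|=1$ as well. Hence
\eqref{gauss} is $\mathfrak z_p1_{|m|_p=1}$ with $|\mathfrak z_p|\asymp|\kappa|_p^{-5/2}$.

The vector \eqref{vp} gives the same result. The factor $1_{p\mid h_{21}}$ does not affect
the argument. The last term of \eqref{vp} contributes nothing, since
$\pi(g\mathsf b)v_p^0=v_p^0$ and $\int_{H(\Z_p)}\bchi_p(\det k)\omega(k)\varphi_p\dd k=0$; here
we use that $\omega(\mathsf b^{-1})\varphi_p^0$ is fixed by the diagonal units. For
$p\mid q_3$ the local integral is $1_{|m|_p=1}$.

At the primes not dividing $M$, the coset of $\diag(rn,r)$ contributes
\[
\lambda(r,n)\chi(r^2n)(r^2n)^{-1/2-it}\,1_{r\mid m\mid rn}.
\]
Put $n_2=|m|$ and $n_1=r^2n/n_2$. The Hecke relation
\[
\sum_{r\mid(n_1,n_2)}\lambda(r,n_1n_2/r^2)=\lambda(1,n_1)\lambda(1,n_2)
\]
produces the coefficients of $\mathcal S(N)$.

Now let $\nu=\infty$ and $T\ge Q^{2\eps}$. By Lemma \ref{l1} we have $n_1n_2\asymp N^2$, and
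we may smoothly restrict $t_1t_2$ and $t_3$ to a small neighbourhood of $1$. Each derivative
$t_i\partial_{t_i}$ of the amplitude costs $O(K^{1/2})$. For $i=2,3$ this holds everywhere, by
the remark on right multiplication above, and for $i=1$ it holds for $t_2\asymp1$. The phase has
logarithmic derivatives $2\pi\kappa_\infty(t_i-1)$. Partial integration in $t_2$ therefore
restricts all $t_i$ to a neighbourhood of $1$. Stationary phase shows that the weight of
$(n_1,n_2)$ is
\[
\mathfrak z_\infty\Big(V_1\Big(\frac{n_1n_2}{N^2}\Big)V_2\Big(\frac{n_2}N\Big)
+Q^{-\eps/2}\,\mathcal V\Big(\frac{n_1}N,\frac{n_2}N\Big)\Big),
\]
up to a negligible error. The relative errors are $O(K/T)$ from the expansion and
$O(K^{-1/2})$ from the factor $\eta$ in the argument of $V_1$. The function $\mathcal V$ and its
derivatives decay rapidly at $0$ and $\infty$, uniformly in $Q$. Moreover,
\[
|\mathfrak z_\infty|\asymp T^{-5/2}
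\Big|\int W_{v_\infty}(\mathsf b\mathsf a(\eta)^{-1}\mathsf b^{-1})\dd\mu_\infty(\eta)\Big|
\asymp T^{-5/2},
\]
because the integrand is $1+O(c)$ by Lemma \ref{l1}. If $T<Q^{2\eps}$, the approximate identity
gives the same formula directly, with $|\mathfrak z_\infty|\asymp1$.

By Mellin inversion and \eqref{max}, the sum with weight $\mathcal V(n_1/N_1,n_2/N_2)$ is
$O(\mathcal L^2)$ for any $N_1,N_2>0$. This proves Proposition \ref{p1}.

\section{Estimating $\mathcal P(N)$--I}

\noindent{\bf 4.1. Amplification.}
Let $\ell$ run over the primes in $(L,2L]$ not dividing $M$. Let
$g_\ell=\mathsf u\diag(\ell,1,1)\in G(\Q_\ell)$, and let $\mathcal P_\ell$ be the period
\eqref{period} with $gg_\ell$ in place of $g$.

The Hecke operator $\diag(\ell,1,1)$ has eigenvalue $\ell\lambda(1,\ell)$. Its cosets form
three orbits under $H(\Z_\ell)$. The orbit of $g_\ell$ has $\ell^2-1$ elements. The other two are
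the central element $\ell^{-1}\in H$ and the Hecke operator $\diag(\ell,1)$ of $H$. Move
these two to $f$. This dilates $V_1$ and replaces $\varphi_\ell^0$ by
$\omega(\ell)\varphi_\ell^0$ and by $\ell^{1/2}(1+\omega(\ell^{-1}))\varphi_\ell^0$,
respectively. In \eqref{unf} the operators $\omega(\ell^{\pm1})$ only rescale $m$. So Section 3
shows that
\[
\lambda(1,\ell)\mathcal P(N)=(\ell-\ell^{-1})\mathcal P_\ell+O(\ell^{-1/2}|\mathfrak z|\mathcal L^2).
\]
We have $\sum_\ell|\lambda(1,\ell)|^2\asymp L/\log L$ by \cite{WY}. Hence there are numbers
$x_\ell$ such that
\begin{equation}\label{amp}
\mathcal P(N)\ll\log Q\,\Big|\sum_\ell x_\ell\mathcal P_\ell\Big|+Q^{-\eps/2}|\mathfrak z|\mathcal L^2,
\qquad\sum_\ell|x_\ell|^2\ll L .
\end{equation}

\noindent{\bf 4.2. A character sum.}
Let $\chi_p$ be a nontrivial character of $\F_p^\times$. A flag is a pair $(x,l)$ of a nonzero
column and a nonzero row in $\F_p^3$, each up to scaling, with $lx=0$. For
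$z\in\mathbb P^1(\F_p)$ put
\[
\Theta_z(x,l)=\chi_p\left(\frac{(x_1z_2-x_2z_1)\,l_3}{x_3\,(l_1z_1+l_2z_2)}\right),
\]
with the value zero if one of the four factors vanishes. Let $\mathscr X_p$ be the span of the
$\Theta_z$ in the $\ell^2$-space of flags. It is stable under $H(\F_p)$.

\begin{lemma}\label{l3}
Let $\gamma\in GL(3,\F_p)$. Write $\gamma^{-1}e_3=(U,d)$ and $e_3^*\gamma=(U',d')$, where $d,d'$
are the last entries. For $F,F'\in\mathscr X_p$ we have
$\langle F,F'\circ\gamma\rangle\ll\vartheta_p\|F\|\|F'\|$, where
\[
\vartheta_p=\begin{cases}
1&\text{if }U=0\text{ and }U'=0,\\
p^{-1/2}&\text{if }d=d'=0,\text{ or if }U\ne0,\ U'\ne0\text{ and }U'U=0,\\
p^{-1}&\text{otherwise.}
\end{cases}
\]
\end{lemma}

The proof is given in Section 6.2.

\medskip
\noindent{\bf 4.3. Cauchy's inequality.}
Choose $Y_1,\dots,Y_8\in\mathfrak j$ spanning a box comparable to $\mathfrak j$, and put
$Y=\sum s_iY_i$. Let $w$ be a smooth function with small support and $w(0)=1$. Then
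\[
v_\infty=\int_{s_1,\dots,s_8\le0}\partial_{s_1}\cdots\partial_{s_8}
\big(w(s)e^{-\mathrm d\psi(Y)}\pi(\exp Y)v_\infty\big)\dd s .
\]
By \eqref{lie}, the $D_{Y_i}$ and the scalar $i$ span a Lie algebra with bounded structure
constants. So the integrand is $\pi(\exp Y)$ applied to a bounded combination of the vectors
$v'$ of Lemma \ref{l1}. Using also \eqref{vnorm}, we see that $\phi_v$ is a sum of $O(1)$ functions
\[
\int\Phi(j)\phi'(\,\cdot\,j)\dd j,\qquad |\Phi|\ll\frac{1_J}{\vol J},\qquad
\|\phi'\|^2\lesssim\frac1{K^{5/2}q_1q_2},
\]
where $\Phi=\prod\Phi_\nu$, and $\Phi_p$ is constant on $J_p$ for $p\mid q_2$.

The contribution of one such function to $\mathcal P_\ell$ is
\[
\int_{[G]}\phi'(x)\sum_{\gamma\in H(\Q)\backslash G(\Q)}\Psi_\ell(\gamma x)\dd x,\qquad
\Psi_\ell(x)=\int_{H(\A)}f(h)\Phi\big((hgg_\ell)^{-1}x\big)\dd h .
\]
We sum over $\ell$, apply Cauchy's inequality on $[G]$, open the square, and average over right
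translation by $\mathbf K=\prod_{p\mid q_2}\mathsf bG(\Z_p)\mathsf b^{-1}$.

At a prime $p\mid q_2$, the function $\Psi_\ell$ is supported on the elements
$h_0k\mathsf b^{-1}$ with $h_0\in H(\Q_p)$ and $k\in G(\Z_p)$. Fix $h_0$. Then $\Psi_\ell$ is a
function of the flag $k\cdot(e_3,e_1^*)$. It is supported on the flags $h\mathsf u\cdot(e_3,e_1^*)$ with
$h\in H(\F_p)$. By \eqref{phip}, it is there a linear combination of the functions
\[
\bchi_p(\det h)\,\bchi_p\big(2-(\mathbf xh)_1/(\mathbf xh)_2\big),\qquad 0\ne\mathbf x\in\F_p^2.
\]
For $\mathbf x=(z_2,-z_1)$ this function is $\pm\Theta_z$, with $\chi_p$ the restriction of
$\bchi_p$ to the units. So Lemma \ref{l3} applies at each $p\mid q_2$ to the inner product of
$\Psi_\ell(x\,\cdot)$ and $\Psi_{\ell'}(\gamma x\,\cdot)$. The bounds multiply, since operator
norms are multiplicative on tensor products.

Next we apply $2|ab|\le|a|^2+|b|^2$ to the two resulting norms, and unfold one sum over
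$\gamma$. Finally we use
\[
|\Psi_\ell(x)|^2\ll\frac{\vol J_H}{\vol J}\int_{H(\A)}|f(h)|^2\big|\Phi((hgg_\ell)^{-1}x)\big|\dd h,
\qquad J_H=H(\A)\cap gg_\ell JJ^{-1}(gg_\ell)^{-1}.
\]
This gives
\begin{equation}\label{cs}
\Big|\sum_\ell x_\ell\mathcal P_\ell\Big|^2\lesssim\frac{L}{K^{5/2}q_1q_2}
\max_\ell\frac{\vol J_H}{\vol J}\int_{[H]}|f(h)|^2\mathcal C_\ell(h)\dd h .
\end{equation}
Here $\mathcal C_\ell(h)$ is the sum of $\vartheta=\prod_{p\mid q_2}\vartheta_p$ over the pairs
$(\ell',\gamma)$, with $\gamma\in H(\Q)\backslash G(\Q)$, for which
\begin{equation}\label{rel}
\gamma hgg_\ell j=h'gg_{\ell'}j'\quad\text{for some }j,j'\in J\mathbf K\text{ and }
h'\in H(\A),\ |\det h'|\asymp B .
\end{equation}
The factor $\vartheta_p$ is the one attached to $h'^{-1}\gamma h$ modulo $p$.

We record the local volumes of $J_H$. If $p^n\,\|\,q_0$, its conjugate by $\mathsf b$ consists of
the $h\in H(\Z_p)$ with $(h-1)(-\kappa^2,2\kappa)^{\mathrm t}$ integral, so the volume is
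$\asymp p^{-4n}$. If $p\mid q_1q_2$, it is the stabilizer in $H(\Z_p)$ of the flag
$\mathsf u\cdot(e_3,e_1^*)$, of volume $\asymp p^{-3}$. At $\ell$ it is the stabilizer of a nonzero
row modulo $\ell$, of volume $\asymp\ell^{-2}$. At the other primes it is $H(\Z_p)$.

At infinity put $\mathsf d=\diag(\Delta^2,\kappa_\infty/K,1)$. Every element of
$\mathsf b^{-1}J_\infty J_\infty^{-1}\mathsf b$ has the form
\begin{equation}\label{round}
\mathsf d^{-1}\exp\big(s_1(E_{21}+E_{32})+s_2E_{31}\big)\big(1+O(cK^{-1/2})\big)\mathsf d,
\qquad s_1,s_2\ll c .
\end{equation}
Suppose that $\mathsf u^{-1}h\mathsf u$ has this form. Its bottom row shows that
$s_1,s_2\ll K^{-1/2}$. So $h_1=\mathsf dh\mathsf d^{-1}$ satisfies $h_1-1\ll K^{-1/2}$ and
$(h_1-1)(-\Delta^2,\pm2\Delta)^{\mathrm t}\ll K^{-1/2}$. The volume is therefore
$\ll K^{-2}\Delta^{-4}$.

Altogether $\vol J_H/\vol J\lesssim Kq_3^6/(\Delta^4q_0^4q_1L^2)$. Since
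$|\mathfrak z|^{-2}\lesssim(q_0q_1q_2K\Delta)^5$, we obtain the following from \eqref{cs} and
Lemma \ref{l2}.

\begin{lemma}\label{l4}
We have
\[
\Big|\mathfrak z^{-1}\sum_\ell x_\ell\mathcal P_\ell\Big|^2\lesssim
\mathcal D\,\max_\ell\ \mathcal A\int_{[H]}f^*(h)\int_{\mathcal Y}\mathcal C_\ell(hy^{-1})\dd y\dd h .
\]
\end{lemma}

\section{A decomposition of the count $\mathcal C_\ell(h)$}

We now express \eqref{rel} through two vectors in the plane. Lift \eqref{rel} to $GL(3)$. It
then holds up to an idele of norm $\asymp1$. After scaling $\gamma$, this idele is a unit at every
prime and is $\asymp1$ at infinity. Put
\[
\varpi=\ell'/\ell,\qquad(\mathbf u,d)=\varpi\gamma^{-1}e_3,\qquad(\mathbf u',d')=e_3^*\gamma .
\]
These rational vectors determine $\ell'$ and $H(\Q)\gamma$, and
\begin{equation}\label{pair}
\mathbf u'\mathbf u+dd'=\varpi .
\end{equation}
Put $U=h^{-1}\mathbf u$ and $U'=\mathbf u'h$. We use the unimodular coordinates
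\[
\xi=2U_1+U_2,\quad\sigma=U_1+U_2,\qquad\xi'=-U_2',\quad\sigma'=U_2'-U_1',
\]
and set $x=d+\xi-\sigma$ and $x'=d'-\xi'+\sigma'$. Then
\begin{equation}\label{XY}
\mathsf u^{-1}(U,d)=(x,\ \xi-2x,\ d)^{\mathrm t},\qquad(U',d')\mathsf u=(U_1',\ -\xi',\ x').
\end{equation}
At a place in $\mathscr S$, these are bounded multiples of $k(1,-2,1)^{\mathrm t}$ and
$e_3^*k^{-1}$, where $k=\mathsf b^{-1}jj'^{-1}\mathsf b$. Replacing $h$ by $hy^{-1}$, with $y$ as
in \eqref{Y}, has the effect
\begin{equation}\label{act}
(\xi,\sigma)\mapsto z(\xi-s\sigma,\sigma),\qquad(\xi',\sigma')\mapsto z^{-1}(\xi'+s\sigma',\sigma').
\end{equation}

\medskip
\noindent{\bf 5.1. The finite places.}
At a prime $p\mid q_0q_1\ell$, the lattices fixed by $J_p$ give
\[
|x|,|x'|\le1,\qquad|\xi|\le\rho,\quad|\xi'|\le\rho',\qquad|d|,|d'|\le Z,
\]
where
\[
(\rho,\rho',Z)=(p^n,p^n,p^{2n})\ \text{ if }p^n\,\|\,q_0,\qquad
(1,1,p)\ \text{ if }p\mid q_1,\qquad(\ell,1,\ell)\ \text{ if }p=\ell .
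\]
At every other prime, including $\ell'$ if $\ell'\neq\ell$, the quantities $U,U',d,d'$ are
integral. In addition $U'\equiv0\bmod q_3^3$.

Fix $\alpha=\max\{1,|d|_p\}$ and $\alpha'=\max\{1,|d'|_p\}$. Then $U$ and $U'$ lie in the boxes
\begin{equation}\label{box}
|\xi|\le\rho,\quad|\xi-\sigma|\le\alpha,\qquad\text{and}\qquad
|\xi'|\le\rho',\quad|\xi'-\sigma'|\le\alpha',
\end{equation}
of volumes $\rho\alpha$ and $\rho'\alpha'$. Under \eqref{act}, the conditions $|x|,|x'|\le1$
hold for a proportion $\mu\ll1/\max\{\alpha,\alpha'\}$ of the units $z$. At the other primes we put
$\rho=\rho'=\alpha=\alpha'=\mu=1$, except that $\rho'=p^{-6n}$, the volume of
$p^{3n}\Z_p^2$, when $p^n\,\|\,q_3$.

\medskip
\noindent{\bf 5.2. The real place.}
Put $\delta=\Delta K^{-1/2}$ and
\[
G_1=xx',\quad G_2=\xi x'-\xi'x,\quad P=\xi x'+\xi'x,\quad
\Sigma=\sigma x'+\sigma'x,\quad\Omega=\xi'\sigma-\xi\sigma' .
\]
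By \eqref{round} and \eqref{XY} we have $x,x'\asymp1$, $\xi,\xi'\ll\Delta$,
$\sigma,\sigma'\ll\Delta^2$, and
\begin{equation}\label{cond}
G_1=\varpi+O(K^{-1/2}),\qquad G_2\ll\delta .
\end{equation}
Under \eqref{act},
\[
z\partial_z(G_1,G_2)=(P-\Sigma,\ P+\Omega),\qquad\partial_s(G_1,G_2)=(-\Sigma,\ \Omega-\Sigma).
\]
So the Jacobian of $(G_1,G_2)$ with respect to $(\log z,s)$ is $\Sigma^2+P\Omega$. We have the
identities
\[
2G_1\Omega=P(\sigma x'-\sigma'x)-G_2\Sigma,\qquad 4G_1\xi\xi'=P^2-G_2^2,
\]
and \eqref{pair} is equivalent to
\[
\sigma x'-\sigma'x=\xi\xi'+G_2+\varpi-G_1 .
\]
Let $r_0=C(\delta+\delta^{1/2})$ with $C$ large, and let $r=\max\{|P|,|\Sigma|^{1/2},r_0\}$. Then
$r\ll\Delta$. The identities give $\xi,\xi'\ll r$ and $\sigma,\sigma'\ll r^2$, and also
\begin{equation}\label{jac}
\Sigma^2+P\Omega=\Sigma^2+\frac{P^4}{8G_1^2}+O\big(r^3\delta+r^2(\delta+\delta^2)\big).
\end{equation}
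This is $\asymp r^4$ when $r>r_0$.

Split dyadically according to $r$, $\alpha\asymp1+|d|$ and $\alpha'\asymp1+|d'|$, keeping the
case $r=r_0$ separate. If $r\ge1$, then $\alpha,\alpha'\ll r^2$, and $U,U'$ lie in bounded dilates
of the boxes \eqref{box} with $\rho=\rho'=r$. If $r<1$, then $\alpha,\alpha'\asymp1$. In this
case we use the boxes $|\xi|,|\xi'|\ll r$, $|\sigma|,|\sigma'|\ll r^2$, and put $\rho=\rho'=r^3$.
Since $|s|\le1/\Delta\ll1/r$, all these boxes are stable under \eqref{act}, up to bounded
dilation.

Let $\mu$ be the proportion of $y\in\mathcal Y$ for which the conditions hold with the given size
of $r$. As before, $x,x'\ll1$ gives $\mu\ll1/\max\{\alpha,\alpha'\}$. If $r>r_0$, then the
rational map $(z,s)\mapsto(G_1,G_2)$ has $O(1)$ nondegenerate preimages of each point, by
B\'ezout's theorem. So \eqref{cond} and \eqref{jac} also give
\[
\mu\ll\Delta\cdot K^{-1/2}\delta\,r^{-4}=\delta^2r^{-4}.
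\]
Thus $\mu\rho\rho'\max\{\alpha,\alpha'\}^2$ is $\ll\delta^2r^2$ for $r>r_0$, and
$\ll\delta^3+\delta^4$ for $r=r_0$. Both bounds are $\ll\Delta^2\delta^2=\Delta^4/K$.

\medskip
From now on $\rho,\rho',\alpha,\alpha',\mu$ denote the products of the local quantities over all
places, and $\beta$ is the product of the local maxima $\max\{\alpha,\alpha'\}$. We have proved
the following.

\begin{lemma}\label{l5}
The terms of $\int_{\mathcal Y}\mathcal C_\ell(hy^{-1})\dd y$ fall into $\lesssim1$ classes. In
each class, $U$ and $U'$ lie in adelic boxes that do not depend on $h$ or $\ell'$ and have
volumes $\asymp\rho\alpha$ and $\asymp\rho'\alpha'$. Each tuple $(\mathbf u,d,\mathbf u',d')$
occurs with weight at most $\mu\vartheta$. Moreover,
\begin{equation}\label{three}
\mu\beta\lesssim1,\qquad
\mu\rho\rho'\beta^2\lesssim\frac{q_0^4q_1L^2\Delta^4}{q_3^6K}\lesssim\frac{q_2\mathcal N}{L},\qquad
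\mu\beta\sqrt{\rho\rho'}\lesssim\frac{\sqrt{q_2\mathcal N}}{L}.
\end{equation}
\end{lemma}

The last bound follows place by place from the second one. The extra saving comes from
$\ell$, where the local factor is $\ll\ell^{1/2}$.

\section{Estimating $\mathcal P(N)$--II}

\noindent{\bf 6.1. Counting.}
We call $\mathcal A\int_{[H]}f^*(h)F(h)\dd h$ the mean of a function $F\ge0$. By Lemma
\ref{l2}, the height attached to any of our boxes has mean $\lesssim1$. By \eqref{amp} and Lemma
\ref{l4}, Proposition \ref{p2} follows if each class of Lemma \ref{l5} has mean
$\lesssim1+\mathcal N$.

Write a box as the image of the unit box under some $g_0$. Put $a=|\det hg_0|$ and
$\mathfrak h=\hgt(hg_0)$. The associated plane lattice has covolume $1/a$ and shortest vector
$\asymp(a\mathfrak h)^{-1/2}$. So the number of $\mathbf u\ne0$ with $U$ in the box, and the number
of $\mathbf u$ with $U$ in a translate of the box, are respectively
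\begin{equation}\label{lat}
\ll\min\{a\mathfrak h,\ a+\sqrt{a\mathfrak h}\}\qquad\text{and}\qquad\ll1+a+\sqrt{a\mathfrak h}.
\end{equation}
The same holds for $\mathbf u'$, with parameters $a',\mathfrak h'$. For the boxes of Lemma \ref{l5}
we have $a\asymp B\rho\alpha$ and $a'\asymp\rho'\alpha'/B$. If $a\le a'$, then
\begin{equation}\label{lat2}
\min\{a\mathfrak h,\ a+\sqrt{a\mathfrak h}\}\big(1+a'+\sqrt{a'\mathfrak h'}\big)
\ll\big(aa'+\sqrt{aa'}\big)(\mathfrak h+\mathfrak h').
\end{equation}
If $a>a'$ we interchange the two vectors. Put $A=\rho\rho'\alpha\alpha'$. Then the number of pairs
of nonzero vectors $\mathbf u,\mathbf u'$ has mean $\lesssim A+\sqrt A$. We distinguish three cases.

\medskip
{\bf Case a.} Suppose that $\mathbf u,\mathbf u'\ne0$, and that $dd'\ne0$ or $d=d'=0$. By
\eqref{pair} and the divisor bound, each triple $(\ell',\mathbf u,\mathbf u')$ allows $\lesssim1$
pairs $(d,d')$. Let $k_1$ and $k_2$ be the products of the primes $p\mid q_2$ with
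$\vartheta_p=1$ and $\vartheta_p=p^{-1/2}$, respectively. Then $\vartheta=k_1k_2^{1/2}/q_2$.

The conditions $U\equiv U'\equiv0\bmod k_1$ divide each volume by $k_1^2$. At a prime
$p\mid k_2$, both vectors are nonzero modulo $p$, and $U'U\equiv0$ or $\varpi$. Fix the line
spanned by $U$ modulo each such prime; there are $\lesssim k_2$ choices. This divides the first
volume by $k_2$. For each $\mathbf u$, the vector $U'$ then lies in $\lesssim1$ translates of a fixed
box of index $k_2$ in the second one. So \eqref{lat2} and \eqref{three} bound the mean by
\begin{align*}
&\lesssim L\mu\sum_{k_1k_2\mid q_2}\frac{k_1k_2^{1/2}}{q_2}\,k_2
\Big(\frac{A}{k_1^4k_2^2}+\frac{\sqrt A}{k_1^2k_2}\Big)\\
&\lesssim\frac{L\mu A}{q_2}+\frac{L\mu\sqrt A}{\sqrt{q_2}}\lesssim\mathcal N+\sqrt{\mathcal N}.
\end{align*}

{\bf Case b.} Suppose that exactly one of $d,d'$ vanishes, say $d=0$; the other case is the
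same. Then $\alpha\asymp1$, and $\ell'$ is determined by $\mathbf u'\mathbf u=\varpi$. We have
$\vartheta=(d',q_2)^{1/2}/q_2$. The sum of this over the possible $d'\ne0$ is
$\lesssim\alpha'/q_2$. By the first two bounds in \eqref{three}, the mean is
\[
\lesssim\frac{\mu\beta}{q_2}\Big(\rho\rho'\beta+\sqrt{\rho\rho'\beta}\Big)
\lesssim\mathcal N+\sqrt{\mathcal N}.
\]

{\bf Case c.} Suppose that $\mathbf u'=0$. Then $d'=x'$ is a bounded nonzero integer, and
$d=\varpi/d'$. If also $\mathbf u=0$, then $d=x$ is an integer. This forces $\ell'=\ell$, and
these terms contribute $\lesssim1$.

If $\mathbf u\ne0$, we use a smaller box at infinity. By \eqref{cond} we have
$\xi-\sigma\ll K^{-1/2}$ and $\xi\ll\delta$. This box has volume $\ll\Delta/K$ and is stable under
\eqref{act}. At the finite places we have $\mu\rho\alpha\lesssim q_0L$. Also $\vartheta=k_1/q_2$,
where $U\equiv0\bmod k_1$. By the first bound in \eqref{lat}, the mean, summed over $\ell'$, is
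\[
\lesssim\frac{BL^2q_0\Delta}{Kq_2}.
\]
In the same way, the terms with $\mathbf u=0$ and $\mathbf u'\ne0$ have mean
$\lesssim L^2q_0\Delta/(BKq_2q_3^6)$. By \eqref{range},
\[
\max\Big\{B,\frac1{Bq_3^6}\Big\}\lesssim\frac{|\kappa|^3}{\mathcal D}
=\frac{q_0^3q_1\Delta^3L}{q_3^6}.
\]
So both means are $\lesssim\mathcal N$. This proves Proposition \ref{p2}, subject to Lemma
\ref{l3}.

\medskip
\noindent{\bf 6.2. Proof of Lemma \ref{l3}.}
We write $\chi$ for $\chi_p$, and we may assume that $p$ is large. We use Deligne's theorem
\cite{D} and the standard properties of hypergeometric sheaves and Fourier transforms
\cite[Chapters 7 and 8]{K}. All sheaves below have bounded rank and bounded ramification.

We have $\sum_z\Theta_z=0$ and $\|\Theta_z\|^2\asymp p^3$, and $SL(2,\F_p)$ permutes the
$\Theta_z$ doubly transitively. Hence $\langle\Theta_z,\Theta_{z'}\rangle=-\|\Theta_z\|^2/p$ for
$z\ne z'$. We may multiply $\gamma$ by scalars, and by $H(\F_p)$ on either side. If
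$U=U'=0$ there is nothing to prove. Two cases remain.

\medskip
{\bf Case a.} Suppose that $U,U'\ne0$ and $U'U=0$. We may take
\[
\gamma x=(x_1-x_2-x_3,\ x_2,\ x_2+x_3).
\]
This commutes with $U_2(\F_p)$, whose eigenspaces in $\mathscr X_p$ are lines. They are spanned by
$\Theta_{(1:0)}$ and by $F_\eta=\sum_z\eta(z)\Theta_{(z:1)}$, where $\eta$ runs over the nontrivial
additive characters. Note that $\|F_\eta\|^2\asymp p^4$. On the $O(p^2)$ flags with $x_2l_1=0$
we have $F_\eta\ll\sqrt p$. On the others put $x_2=l_1=1$, $x_3=s$ and $l_3=r$. Then
\[
\Theta_{(1:0)}=\chi(-r/s),\qquad F_\eta=\eta(x_1)\chi(r/s)C(s,r),\qquad
C(s,r)=\sum_w\eta(sw)\chi\Big(\frac w{r-w}\Big),
\]
and $\gamma$ sends $(x_1,s,r)$ to $(x_1-1-s,s+1,r+1)$. The claim for $\Theta_{(1:0)}$ is now
immediate. For $F_\eta$ we get
\[
\langle F_\eta,F_\eta\circ\gamma\rangle=p\sum_{r,s}\eta(1+s)\chi\Big(\frac{r(s+1)}{s(r+1)}\Big)
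C(s,r)\overline{C(s+1,r+1)}+O(p^3).
\]
For fixed $r\ne0$, the function $C(s,r)$ is the Fourier transform of a Kummer sheaf that is
unramified at infinity. So it has weight one, is lisse for $s\ne0$, and has unipotent
monodromy at $s=0$. The factor $\overline\chi(s)$ then leaves no invariants at $s=0$. Hence the
sum over $s$ is $O(p^{3/2})$, and the inner product is $O(p^{7/2})$, as required.

\medskip
{\bf Case b.} In all other cases we may assume that $\gamma$ is a nondiagonal element of
$SL(2,\F_p)$ acting on the last two coordinates. It is antidiagonal exactly when $d=d'=0$. The map
$(x,l)\mapsto(l^{\mathrm t},x^{\mathrm t})$ replaces $\chi$ by $\overline\chi$ and $\gamma$ by its
inverse transpose. So if $\gamma$ is not antidiagonal, we may assume that its second column has no
zero entry. Let $P_1=(0:1)$, $P_2=(1:0)$ and $P_i'=\gamma^{-1}P_i$. Our assumption reads
\begin{equation}\label{gen}
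P_1\notin\{P_1',P_2'\}.
\end{equation}
We must save $p^{1/2}$ in the antidiagonal case, and $p$ under \eqref{gen}. Choose a coordinate
on $\mathbb P^1$ in which these four points are finite.

Now $\gamma$ commutes with $\diag(*,1,1)$. The eigenspaces of this torus in $\mathscr X_p$ are the
plane spanned by $\Theta_{(1:0)}$ and $\Theta_{(0:1)}$, and the lines spanned by
$F_\eta=\sum_{z\ne0}\eta(z)\Theta_{(1:z)}$, with $\eta$ a nontrivial multiplicative character.
Again $\|F_\eta\|^2\asymp p^4$. On the $O(p^2)$ flags with $x_1l_1=0$ we have $F_\eta\ll\sqrt p$,
with $O(p)$ exceptions. So these flags may be ignored. Write the other flags as
\[
x=(1,a_1,a_2),\qquad l=(-1,b_2,-b_1),\qquad a_1b_2-a_2b_1=1,
\]
and put $a=(a_1:a_2)$ and $b=(b_1:b_2)$. Each pair $a\ne b$ comes from $p-1$ flags. In the sums
over $(a,b)$ below we may discard the diagonal and the lines through the four points, by
Weil's bound.

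Up to a factor of absolute value $p-1$, the four inner products on the plane are the sums
$\sum_{a,b}\chi(R_i/R_j')$, where
\[
R_1=\frac{(a-P_1)(b-P_1)}{(a-P_2)(a-b)},\qquad R_2=\frac{b-P_1}{(a-P_2)(b-P_2)},
\]
and a prime replaces each $P_i$ by $P_i'$. For $i=j$ the variables separate, and one of the two
complete sums vanishes, so we get $O(p)$. For $i\ne j$, Weil's bound in $a$ gives $O(p^{3/2})$.
Now assume \eqref{gen}. For $R_2/R_1'$, the sum over $a$ is lisse at $b=P_1$, where the remaining
factor is ramified. For $R_1/R_2'$, the sum over $a$ is $O(1)$ if $P_2=P_2'$, and otherwise it is a
geometrically irreducible sheaf of rank two in $b$. So these two sums are also $O(p)$.

It remains to treat $F_\eta$. The substitution $z=a_1-a_2w_1/w_2$ gives
\[
|\langle F_\eta,F_\eta\circ\gamma\rangle|=(p-1)|\mathfrak S|+O(p^3),
\]
where
\begin{gather*}
\mathfrak S=\sum_{a,b}\chi\Big(\frac{(b-P_1)(a-P_2')}{(b-P_1')(a-P_2)}\Big)
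\Gamma(a,b)\overline{\Gamma'(a,b)},\\
\Gamma(a,b)=\sum_{w\in\mathbb P^1}\chi\Big(\frac{w-P_1}{w-b}\Big)\eta\Big(\frac{w-a}{w-P_2}\Big).
\end{gather*}
The summand is the trace function of a tame sheaf
$\mathscr H=\mathscr K\otimes\mathscr F\otimes\mathscr F'^\vee$ of weight two, where $\mathscr K$ is
the Kummer factor. The sheaf $\mathscr F$ has rank two. It is a Kummer twist of the pullback of the
Gauss hypergeometric sheaf under the cross-ratio of $P_1,P_2,a,b$, and it is geometrically
irreducible for fixed $b$. Along each of the lines $a=P_i$, $b=P_i$ and $a=b$, its monodromy is a
nontrivial pseudoreflection. The determinant is the product of the characters attached to the
two colliding points. In particular, the monodromy is unipotent along $b=P_1$ and along
$a=P_2$.

For fixed $b$, the sheaves $\mathscr K\otimes\mathscr F$ and $\mathscr F'$ are not geometrically
isomorphic. If $P_2\ne P_2'$, only the second has invariants at $a=P_2$. If $P_2=P_2'$, only
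the first is ramified at $a=P_1$. Hence $\mathfrak S\ll p^{5/2}$, which settles the antidiagonal
case.

Assume \eqref{gen}. The sum over $a$ is minus the trace function of a tame sheaf $\mathscr G$ on the
$b$-line, whose stalks are the groups $H^1_c$ of the fibres. There is an exact sequence
\[
0\to\mathscr G_0\to\mathscr G\to\mathscr G_1\to0 .
\]
Here $\mathscr G_0$ is the sum of the invariants of $\mathscr H$ at the punctures and has weights
at most two, while $\mathscr G_1$ is pure of weight three. We claim that $1$ is not an eigenvalue of
the monodromy of $\mathscr G_1$ at $b=P_1$. This implies $\mathfrak S\ll p^2$, which is what we need.

Blow up the point $a=b=P_1$. The fibre over $b=P_1$ becomes a union $C_0\cup C_1$ of two lines
of multiplicity one, where $C_1$ is the exceptional curve. We apply A'Campo's formula for tame
nearby cycles \cite{AC}, \cite[Exp.~I]{SGA}. It says that the multiplicity of an eigenvalue on
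$\mathscr G$ is the sum over $i$ of its multiplicity in the monodromy of $\mathscr H$ around $C_i$,
weighted by minus the Euler characteristic of $C_i$ with the node and the punctures removed.
Around $C_0$, the monodromy is $\chi$ times a unipotent transformation, so $C_0$ contributes
nothing to the eigenvalue $1$. The curve $C_1$ has three points removed, so its weight is $1$.

Around $C_1$, the monodromy of $\mathscr K\otimes\mathscr F$ is a scalar, because the cross-ratio
is nonconstant on $C_1$. Near $a=b=P_1$, the sheaf $\mathscr F'$ is ramified only along the
diagonal. Let $\mathscr F''$ be its generalized eigenspace for this scalar, of rank $j\in\{0,1,2\}$.
The monodromy around $C_1$ is unipotent exactly on the local summand
$\mathscr K\otimes\mathscr F\otimes\mathscr F''^\vee$. So the eigenvalue $1$ has multiplicity $2j$
on $\mathscr G$. This summand has $j$ independent invariants along $a=P_1$. It has at least $j$
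along $a=b$, because $\mathscr F$ and $\mathscr F'$ have conjugate monodromy there. Hence the
eigenvalue $1$ already has multiplicity at least $2j$ on $\mathscr G_0$. This proves the claim and
Lemma \ref{l3}, and completes the proof of Theorem \ref{t3}.

\end{document}
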